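\documentclass[a4paper, oneside, 10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\Hit}{\operatorname{Hit}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\Gs}{\mathsf{G}_{\mathrm{split}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}

\title[Separation of closed curves by traces]{Separation of closed curves by traces and applications to Hitchin representations}
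\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
There are arbitrarily large families of closed curves on a surface whose lengths agree in every hyperbolic metric. It has been asked whether such coincidences persist for traces in $\SL_n$ for every $n$. We show that they do not. Two elements of a free group, or of a closed surface group, that have the same trace in every representation into $\SL_8(\bC)$ are conjugate.

We give two applications. First, for $n\ge 8$, the simple root lengths of all primitive closed geodesics are algebraically independent functions on the $\PSL_n(\bR)$-Hitchin component. In particular, a generic Hitchin representation has simple length spectrum. Second, free groups and surface groups have polynomial conjugacy separability growth.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge 2$. Each closed curve on $S$ has a length function on the Teichm\"uller space. When the curve is simple, this function generates the twist flow along it \cite{wolpert}. One might expect to recover a curve from its length function, but this is not possible. Horowitz \cite{horowitz} found arbitrarily large families of non-conjugate words in a free group that have the same trace in every representation into $\SL_2(\bC)$. Randol \cite{randol} deduced that the length spectrum of every closed hyperbolic surface has unbounded multiplicity.

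The simplest examples, such as $a^2b^2ab$ and $a^2bab^2$, are obtained by reading a word backwards. They exist because a generic pair of $2\times 2$ matrices is conjugate to the pair of its transposes. Larger matrices have no such symmetry, and so one can ask what happens in higher rank.

In higher rank, the Teichm\"uller space is replaced by the Hitchin component. A curve $\gamma$ now has a length function $\ell^{\mathbf a}_\gamma(\rho)=\mathbf a(\lambda(\rho(\gamma)))$ for every linear functional $\mathbf a$, where $\lambda$ is the Jordan projection. For simple curves, these are the Hamiltonians of the Goldman flows \cite{goldman86}, which are the basic examples of cataclysm deformations. Jung \cite{jung25,jung26} used these flows and their limits to show that suitable length functions are non-constant. From this he obtained information on which Hitchin representations are strongly dense in the sense of Breuillard--Green--Guralnick--Tao \cite{bggt}; see also Long--Reid--Wolff \cite{lrw}. Results of this kind treat one curve at a time. Relations between the lengths of \emph{different} curves lead back to the problem of Horowitz.

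Call two elements of a group \emph{$\SL_n$-equivalent} if they have the same trace in every representation into $\SL_n(\bC)$. The existence of non-conjugate $\SL_n$-equivalent words for $n\ge 3$ is an open question discussed by Kapovich--Levitt--Schupp--Shpilrain \cite{klss} and by Lawton--Louder--McReynolds \cite{llm}; see \cite{anderson} for background. It is shown in \cite{llm} that traces separate conjugacy classes in free and surface groups if $n$ is allowed to depend on the elements. Whether a single $n$ works for all elements is left open there and, as far as we know, has remained so. Our main theorem answers this question.

\begin{theorem}\label{thm:trace}
Let $\Gamma$ be a finitely generated free group or the fundamental group of a closed orientable surface of genus at least two. Let $n\ge 8$. Then two elements of $\Gamma$ are $\SL_n$-equivalent if and only if they are conjugate.
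\end{theorem}

Our method does not reach the range $3\le n\le 7$. In particular, the much studied case $n=3$ is not settled here.

The first application determines all algebraic relations among length functions on the Hitchin component $\Hit_n(S)$ of $\PSL_n(\bR)$. There are obvious ones, since the Jordan projection of $\gamma$ determines those of all conjugates of all powers of $\gamma$. We show that there are no others. Let $\alpha_1,\dots,\alpha_{n-1}$ be the simple roots.

\begin{theorem}\label{thm:independence}
Let $n\ge 8$. Let $\gamma_1,\dots,\gamma_m$ be primitive elements of $\pi_1(S)$ such that $\gamma_i$ is not conjugate to $\gamma_j^{\pm1}$ for $i\ne j$. Then the $m(n-1)$ functions $\ell^{\alpha_k}_{\gamma_i}$ on $\Hit_n(S)$ are algebraically independent over $\bR$.
\end{theorem}

Here \emph{primitive} means non-trivial and not a proper power. In particular, the Hamiltonian vector fields of these functions are linearly independent. We say that a property is \emph{generic} if it holds outside a countable union of proper real analytic subsets.

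\begin{corollary}\label{cor:generic}
Let $n\ge 8$. For generic $\rho\in\Hit_n(S)$, the translation lengths in the symmetric space of the primitive unoriented closed geodesics of $S$ are algebraically independent over $\bQ$. The same holds for their Hilbert lengths. In particular, both primitive length spectra are simple.
\end{corollary}

Thus the conclusion of Randol's theorem fails as badly as it can. For the other split groups of large rank we prove the following.

\begin{theorem}\label{thm:other}
Let $\G$ be a complex simple adjoint group that has rank at least $8$, or is of type $A_7$ or $E_7$. For a generic $\Gs$-Hitchin representation $\rho$, the equality $\lambda(\rho(u))=\lambda(\rho(v))$ holds only if $v$ is conjugate to $u$ or to $u^{-1}$.
\end{theorem}

The second application concerns finite quotients. The \emph{conjugacy separability growth} $\operatorname{Conj}_\Gamma(L)$ is the least $N$ such that any two non-conjugate elements of word length at most $L$ have non-conjugate images in some finite group of order at most $N$. This function was introduced in \cite{llm}, where a superexponential upper bound is given for free and surface groups. It is also observed there that a statement like Theorem~\ref{thm:trace} would give a polynomial bound. We obtain an explicit one.

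\begin{theorem}\label{thm:conj}
Let $\Gamma$ be as in Theorem~\ref{thm:trace}, with a fixed word metric. There is a constant $C$ with the following property. If $u,v\in\Gamma$ are non-conjugate and have length at most $L$, then there exist a prime $p\le CL$ and a representation $\rho:\Gamma\to\GL_8(\bF_p)$ with $\tr\rho(u)\ne\tr\rho(v)$. In particular, $\operatorname{Conj}_\Gamma(L)\le (CL)^{64}$.
\end{theorem}

The proof of Theorem~\ref{thm:trace} has three steps. First, we shear an $8$-dimensional representation of a free group and look at the leading term of the trace. In this term, a generator and its inverse act by unrelated $4\times4$ matrices. Second, traces of $4\times 4$ matrices record how often any four letters occur in given relative positions in a cyclic word. Third, these counts determine the cyclic word.

The third step is an instance of the reconstruction problem for necklaces, and its Fourier and Galois theoretic framework is not new. Gr\"unbaum--Moore \cite{gm} showed that correlations of order up to six determine a rational-valued function on a cyclic group; see also \cite{rs,pebody04}. Pebody \cite{pebody07} showed that order three suffices for subsets of cyclic groups of odd order. We need order four for words of any length, and we include a proof.

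The passage from free groups to surface groups uses the twisting argument of Baumslag \cite{baumslag}; see Louder--Touikan \cite{lt} for conjugacy in free quotients of more general groups. The use of division algebras in Section~\ref{sec:eigen} goes back to Deligne--Sullivan \cite{ds} and Borel \cite{borel}. The comparison of eigenvalues through irreducible Galois modules follows Prasad--Rapinchuk \cite{pr}.

\subsection*{Organization}
Section~\ref{sec:prelim} recalls Hitchin components and the results that we quote. In Section~\ref{sec:words} we show that cyclic words are determined by traces of $4\times 4$ matrices. Theorem~\ref{thm:trace} is proved in Section~\ref{sec:traces}, where we also show that the eigenvalues of different words are multiplicatively independent. Section~\ref{sec:app} contains the proofs of Theorems~\ref{thm:independence}, \ref{thm:other} and \ref{thm:conj}.

\section{Hitchin representations and algebraic preliminaries}\label{sec:prelim}

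\subsection{Hitchin components}\label{sec:hitchin}
Let $\G$ be a complex simple adjoint group, and let $\Gs$ be the identity component of its split real form. Let $\mathfrak a$ be a split Cartan subspace, $\mathfrak a^+$ an open Weyl chamber, and $\lambda:\Gs\to\overline{\mathfrak a^+}$ the Jordan projection. Let $\tau:\PGL_2(\bC)\to\G$ be the principal homomorphism. A representation of $\pi_1(S)$ is \emph{Fuchsian} if it is the composition of $\tau$ with the holonomy of a hyperbolic structure on the oriented surface $S$.

Let $\mathcal H$ be the connected component of $\Hom(\pi_1(S),\Gs)$ that contains the Fuchsian representations. Its points are the \emph{Hitchin representations}, and the \emph{Hitchin component} is $\mathcal H/\Gs$. We use the following facts.
\begin{itemize}
\item The Hitchin component is a connected real analytic manifold, and Hitchin representations have finite centralizer in $\G$ \cite{hitchin}.
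\item If $\rho\in\mathcal H$ and $\gamma\ne1$, then $\rho(\gamma)$ is conjugate into $\exp\mathfrak a^+$ \cite{labourie,fg}. Hence $\ell^{\mathbf a}_\gamma$ is real analytic for every $\mathbf a\in\mathfrak a^*$.
\item A representation with finite centralizer is a smooth point of the representation variety, over $\bR$ and over $\bC$. The dimension there is $(2g-1)\dim\G$ \cite{goldman84}.
\end{itemize}

As in \cite{lrw}, it follows that $\mathcal H$ lies in a single irreducible component $\mathcal X$ of $\Hom(\pi_1(S),\G)$, and that $\mathcal X$ contains a neighborhood of $\mathcal H$. Moreover, a holomorphic germ at a point of $\mathcal H$ that vanishes on $\mathcal H$ is zero. In particular, $\mathcal H$ is Zariski dense in $\mathcal X$. The variety $\mathcal X$ is invariant under conjugation, and under the automorphisms of $\pi_1(S)$ induced by orientation-preserving homeomorphisms.

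\subsection{Word maps, logarithms and specialization}
We quote three results.

\begin{theorem}[Borel \cite{borel}]\label{thm:borel}
If $w$ is a non-trivial element of the free group of rank $r$, then the word map $w:\SL_n^r\to\SL_n$ is dominant.
\end{theorem}

\begin{theorem}[Ax {\cite[Theorem 3]{ax}}]\label{thm:ax}
Let $z_1,\dots,z_d$ be holomorphic germs at a point of a complex manifold, and let $y_i=e^{z_i}$. Suppose that no non-trivial monomial $\prod y_i^{e_i}$ with $e_i\in\bZ$ is constant. Then the transcendence degree of $\bC(y_1,\dots,y_d,z_1,\dots,z_d)$ over $\bC$ is at least $d$ plus the generic rank of the Jacobian matrix of $(z_1,\dots,z_d)$.
\end{theorem}

\begin{lemma}[{\cite[Chapter VII]{lang}}]\label{lem:special}
Let $B$ be an integrally closed domain, $\mathfrak p$ a prime ideal, and $P\in B[T]$ a monic polynomial. Let $\overline P$ be its reduction, viewed over the fraction field of $B/\mathfrak p$.
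\begin{enumerate}
\item Every monic factor of $P$ over the fraction field of $B$ lies in $B[T]$. In particular, $P$ is irreducible if $\overline P$ is.
\item If $\overline P$ is separable, then its Galois group is, as a permutation group, a subgroup of the Galois group of $P$.
\end{enumerate}
\end{lemma}

\section{Cyclic words and their correlations}\label{sec:words}

Throughout this section, $\mathcal A$ is a finite alphabet and $C=\bZ/L$. We regard a word $u=u_0u_1\cdots u_{L-1}$ of length $L\ge1$ as a function $C\to\mathcal A$. No cancellation takes place in this section. Given square matrices $(A_s)_{s\in\mathcal A}$, we write $A_u=A_{u_0}\cdots A_{u_{L-1}}$.

\subsection{Correlations from traces}

\begin{definition}
The \emph{$k$-point correlations} of $u$ are the numbers
\[
N_u(s_1,\dots,s_k;d_1,\dots,d_k)=\#\{i\in C\mid u_{i+d_j}=s_j\text{ for all }j\},\qquad s_j\in\mathcal A,\ d_j\in C .
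\]
\end{definition}

Repeated pairs $(s_j,d_j)$ are allowed, so the $4$-point correlations include the $k$-point correlations for $k\le4$.

\begin{lemma}\label{lem:walk}
Let $u$ and $v$ be words of length $L$. Suppose that $\tr A_u=\tr A_v$ for all complex $4\times4$ matrices $(A_s)$. Then $u$ and $v$ have the same $4$-point correlations.
\end{lemma}

\begin{proof}
If two equal offsets carry different letters, both counts vanish. Otherwise, we remove repetitions, translate and reorder. We may then assume that $0=d_1<\dots<d_k<d_{k+1}:=L$, with $k\le4$. By padding with zeros, we see that the hypothesis also holds for $k\times k$ matrices. Index their entries by $\bZ/k$, let $E_{ij}$ be the elementary matrices, and put
\[
A_s=\sum_{j}x_jE_{jj}+\sum_{j\,:\,s_j=s}y_jE_{j-1,j},
\]
where $x_j$ and $y_j$ are variables.

The trace of $A_u$ is a sum over closed walks of length $L$ on $\bZ/k$. At time $i$, a walk may stay at $j$, with weight $x_j$. If $u_i=s_j$, it may instead take the arrow from $j-1$ to $j$, with weight $y_j$. Consider the monomial
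\[
y_1\cdots y_k\prod_{j=1}^k x_j^{\,d_{j+1}-d_j-1}.
\]
A walk with this weight takes every arrow once. If it takes the first arrow at time $i$, then it takes the $j$-th arrow at time $i+d_j$. Such a walk exists exactly when $u_{i+d_j}=s_j$ for all $j$, and it is then unique. Hence the coefficient of this monomial is $N_u(s_1,\dots,s_k;d_1,\dots,d_k)$.
\end{proof}

\subsection{Reconstruction from four points}
Let $\zeta=e^{2\pi\sqrt{-1}/L}$. For $f:C\to\bC$ and $\theta\in C$, put $\widehat f(\theta)=\sum_i f(i)\zeta^{\theta i}$. A \emph{unit} is an element $a\in(\bZ/L)^\times$, and $\sigma_a$ is the automorphism of $\bQ(\zeta)$ that sends $\zeta$ to $\zeta^a$. If $f$ is rational-valued, then $\sigma_a\widehat f(\theta)=\widehat f(a\theta)$.

For a prime $p$, write $C=C_p\oplus C_{p'}$, where $C_p$ is the Sylow $p$-subgroup. Let $\bZ_{(p)}$ be the ring of rational numbers with denominator prime to $p$. For $\Psi\subset C_{p'}$, let $\Pi_\Psi$ be the operator on functions that multiplies the Fourier transform by the indicator function of $C_p\oplus\Psi$.

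\begin{lemma}\label{lem:projector}
If $\Psi$ is invariant under units, then $\Pi_\Psi$ maps $\bZ$-valued functions to $\bZ_{(p)}$-valued functions.
\end{lemma}

\begin{proof}
The operator is convolution with the function
\[
i\longmapsto \frac1L\Big(\sum_{y\in C_p}\zeta^{-yi}\Big)\Big(\sum_{\psi\in\Psi}\zeta^{-\psi i}\Big).
\]
The first sum is $0$ or $|C_p|$. The second is a Galois invariant algebraic integer, so it lies in $\bZ$. Hence this function takes values in $|C_{p'}|^{-1}\bZ$.
\end{proof}

\begin{theorem}\label{thm:necklace}
Two words of length $L$ with the same $4$-point correlations differ by a cyclic rotation.
\end{theorem}

\begin{proof}
We use induction on $L$. The case $L=1$ is clear. Let $u$ and $v$ be the words, and let $f_s$ and $g_s$ be the indicator functions of the positions of the letter $s$ in $u$ and in $v$. If $k\le4$ and $\theta_1+\dots+\theta_k=0$, then
\[
\prod_{j=1}^k\widehat{f_{s_j}}(\theta_j)=\sum_{d_2,\dots,d_k}N_u(s_1,\dots,s_k;0,d_2,\dots,d_k)\,\zeta^{\theta_2d_2+\dots+\theta_kd_k}.
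\]
Therefore,
\begin{equation}\label{eq:fourier}
\prod_{j=1}^k\widehat{f_{s_j}}(\theta_j)=\prod_{j=1}^k\widehat{g_{s_j}}(\theta_j)\qquad\text{whenever }k\le4\text{ and }\textstyle\sum\theta_j=0.
\end{equation}

Consider the vectors $U(\theta)=(\widehat{f_s}(\theta))_s$ and $V(\theta)=(\widehat{g_s}(\theta))_s$. The case $k=2$ says that $U(\theta)U(\theta)^*=V(\theta)V(\theta)^*$. Hence $U$ and $V$ have the same support $\Omega\subset C$, and
\[
V(\theta)=c(\theta)U(\theta),\qquad c(\theta)\in\bQ(\zeta),\qquad |c(\theta)|=1\qquad(\theta\in\Omega).
\]
The set $\Omega$ is invariant under units, and $c(a\theta)=\sigma_ac(\theta)$. In particular, $c(-\theta)=c(\theta)^{-1}$. By the case $k=4$ of \eqref{eq:fourier}, the formula
\[
\delta(\theta-\theta')=c(\theta)/c(\theta'),\qquad\theta,\theta'\in\Omega,
\]
gives a well-defined function $\delta$ on the difference set $\Omega-\Omega$.

Suppose that $\Omega\subset pC$ for some prime $p\mid L$. Then $u$ and $v$ are $p$-th powers of words of length $L/p$. These words have the same $4$-point correlations, and we are done by induction. So we assume that $\Omega\not\subset pC$ for every prime $p\mid L$.

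\smallskip
\emph{Step 1. Let $p\mid L$. There are $\psi\in C_{p'}$ and $y_0\in pC_p$ such that $\Omega$ contains $y_0+\psi$, and also contains $y+\psi$ for every generator $y$ of $C_p$.}

Choose a letter $s$ such that the Fourier transform of $f=f_s$ is not supported in $pC$. Then $f$ is not invariant under translation by $L/p$. Since $f$ takes only the values $0$ and $1$, the function
\[
h(i)=\sum_{j=0}^{p-1}f(i+jL/p)
\]
takes some value in $\{1,\dots,p-1\}$. Its Fourier transform is $p\widehat f$ on $pC$ and zero elsewhere.

Let $\Psi$ be the set of $\psi\in C_{p'}$ such that $\Omega$ meets $pC_p+\psi$. This set is invariant under units. If $\Omega$ contained no element $y+\psi$ with $\psi\in\Psi$ and $y$ a generator of $C_p$, we would have $h=p\,\Pi_\Psi f$. By Lemma~\ref{lem:projector}, all values of $h$ would then be divisible by $p$, which is false. So $\Omega$ contains such an element $y+\psi$. The units that act trivially on $C_{p'}$ permute the generators of $C_p$ transitively, and the claim follows.

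\smallskip
\emph{Step 2. For each $p\mid L$, the function $\delta$ is defined on all of $C_p$ and is a character of $C_p$.}

Let $Y=\{y\in C_p\mid y+\psi\in\Omega\}$, with $\psi$ as in Step 1. Fix a generator $e$ of $C_p$, and let $x\in C_p$. If $x$ is a generator, then $Y$ contains
\[
y_0-e,\qquad y_0,\qquad y_0+x .
\]
If $x$ is not a generator, then $Y$ contains
\[
y_0-e-x,\qquad y_0-e,\qquad y_0 .
\]
In both cases the two consecutive differences are $e$ and $x$, in some order. Hence $x\in\Omega-\Omega$ and $\delta(x+e)=\delta(x)\delta(e)$. Since $\delta(0)=1$, the claim follows.

\smallskip
\emph{Step 3. Conclusion.}

There is $m\in C$ such that the character $\theta\mapsto\zeta^{\theta m}$ agrees with $\delta$ on every $C_p$. Replacing $v_i$ by $v_{i+m}$ multiplies $c(\theta)$ by $\zeta^{-\theta m}$. After this rotation,
\begin{equation}\label{eq:constant}
c(\theta)=c(\theta')\qquad\text{whenever }\theta,\theta'\in\Omega\text{ and }\theta-\theta'\in C_p\text{ for some prime }p.
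\end{equation}
The group of units is generated by units $a$ that act trivially on $C_{p'}$ for some $p$. For such a unit, $a\theta-\theta\in C_p$, and so $\sigma_ac(\theta)=c(a\theta)=c(\theta)$. Thus $c(\theta)$ is rational, and $c(\theta)=\pm1$.

Now take $p=2$, allowing $C_2=0$. By \eqref{eq:constant}, the sign $c(\theta)$ depends only on the component of $\theta$ in $C_{2'}$. Let $\Psi\subset C_{2'}$ be the set of components of those $\theta\in\Omega$ with $c(\theta)=-1$. It is invariant under units, and
\[
g_s=f_s-2\,\Pi_\Psi f_s\qquad\text{for all }s\in\mathcal A.
\]
By Lemma~\ref{lem:projector}, the integers $g_s(i)-f_s(i)$ are even. They lie in $\{-1,0,1\}$, so they vanish. Therefore $u=v$.
\end{proof}

\section{Traces and eigenvalues}\label{sec:traces}

\subsection{Free groups}
Let $F$ be the free group on $a_1,\dots,a_r$, and let $\mathcal A=\{a_1^{\pm1},\dots,a_r^{\pm1}\}$. The following observation will be used twice.

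\begin{lemma}\label{lem:rankone}
Let $(\ell_s)_{s\in\mathcal A}$ be pairwise distinct lines in $\bC^2$. Let $P_s$ be a $2\times2$ matrix with image $\ell_s$ and kernel $\ell_{s^{-1}}$. Then $\tr P_u\ne0$ for every non-empty cyclically reduced word $u$.
\end{lemma}

\begin{proof}
Write $P_s=e_s\otimes e_s^*$. Then $\tr P_u$ is the product of the numbers $e^*_{u_i}(e_{u_{i+1}})$, with indices taken cyclically. Such a number vanishes only if $u_{i+1}=u_i^{-1}$.
\end{proof}

\begin{theorem}\label{thm:free}
Let $n\ge8$. Then $\SL_n$-equivalent elements of $F$ are conjugate.
\end{theorem}

\begin{proof}
Let $u$ and $v$ be $\SL_n$-equivalent. For a character $\chi:F\to\bC^\times$, the representation $\operatorname{diag}(\chi,\chi,\chi^{-2},1,\dots,1)$ gives
\[
2\chi(u)+\chi(u)^{-2}=2\chi(v)+\chi(v)^{-2}.
\]
Comparing these Laurent polynomials in $\chi$, we see that $u$ and $v$ have the same image in the abelianization. Every representation of $F$ into $\GL_n(\bC)$ is the product of a character and a representation into $\SL_n(\bC)$. Hence $u$ and $v$ have the same trace in every representation into $\GL_n(\bC)$. By adding a trivial summand, we see that the same is true for $\GL_8(\bC)$.

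Choose pairwise distinct lines $\ell_s\subset\bC^2$, and let $P_s$ be the projection onto $\ell_s$ along $\ell_{s^{-1}}$. Then $P_s+P_{s^{-1}}=1$ and $P_sP_{s^{-1}}=0$. Let $A_s\in\GL_4(\bC)$, for $s\in\mathcal A$, be arbitrary matrices. We impose no relation between $A_s$ and $A_{s^{-1}}$. For $t\in\bC^\times$, define operators on $\bC^2\otimes\bC^4$ by
\[
\rho_t(s)=t\,P_s\otimes A_s+t^{-1}P_{s^{-1}}\otimes (A_{s^{-1}})^{-1}.
\]
We have $\rho_t(s)\rho_t(s^{-1})=P_s\otimes 1+P_{s^{-1}}\otimes1=1$. So $\rho_t$ is a representation of $F$ into $\GL_8(\bC)$. It is obtained from $\rho_1$ by shearing each generator $s$ by $(tP_s+t^{-1}P_{s^{-1}})\otimes1$.

We may assume that $u$ and $v$ are cyclically reduced. If $u$ has length $L$, then
\[
\tr\rho_t(u)=(\tr P_u)(\tr A_u)\,t^L+\text{terms of lower degree in }t,
\]
and $\tr P_u\ne0$ by Lemma~\ref{lem:rankone}. The same holds for $v$. Taking every $A_s$ to be the identity, we find that $v$ also has length $L$ and that $\tr P_u=\tr P_v$. If $L=0$, we are done. Otherwise, $\tr A_u=\tr A_v$ for all invertible $4\times4$ matrices, and hence for all $4\times 4$ matrices. By Lemma~\ref{lem:walk} and Theorem~\ref{thm:necklace}, the word $v$ is a cyclic rotation of $u$.
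\end{proof}

\subsection{Surface groups}\label{sec:surface}
Let $R$ be a sphere with $g+1$ holes, equipped with a hyperbolic metric whose boundary components are geodesics of length one. We identify $S$ with the double $R\cup\overline R$. In this subsection, $F=\pi_1(R)$, and $c_0,\dots,c_g\in F$ represent the oriented boundary components. Let $\pi:S\to R$ be the folding map, and let $\mathsf T$ be the product of the Dehn twists along the components of $\partial R$. For $N\in\bZ$, put
\[
f_N=(\pi\circ \mathsf T^N)_*:\pi_1(S)\to F .
\]

We also fix automorphisms $\phi_1,\phi_2,\dots$ of $\pi_1(S)$, induced by orientation-preserving homeomorphisms, such that any two of the curves $\phi_j^{-1}(c_0)$ fill $S$. Suitable powers of a pseudo-Anosov map have this property \cite[Proposition 4.6]{mm}.

\begin{lemma}\label{lem:fold}
Let $U$ be a set of $m$ non-trivial elements of $\pi_1(S)$. There is $j\le m+1$ such that, for all large $N$, the homomorphism $f=f_N\circ\phi_j$ has the following properties.
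\begin{enumerate}
\item $f(u)\ne1$ for all $u\in U$.
\item Let $u,v\in U$, and let $p,q$ be non-zero integers. If $f(u^p)$ is conjugate to $f(v^q)$, then $u^p$ is conjugate to $v^q$.
\end{enumerate}
\end{lemma}

\begin{proof}
A closed geodesic crosses all but at most one of the curves $\phi_j^{-1}(c_0)$. So, after applying some $\phi_j$ with $j\le m+1$, we may assume that every element of $U$ crosses $\partial R$. After adding inverses to $U$, we may also assume that $p,q>0$. All constants below depend on $U$, but not on $N$, $p$ or $q$.

Cut the geodesic representative of $u\in U$ along $\partial R$, and replace each piece by the homotopic arc orthogonal to the boundary. This represents $u$ by a closed path $\alpha_1\beta_1\cdots\alpha_{2k}\beta_{2k}$. Here $\alpha_i$ is an orthogeodesic, which lies in $R$ for odd $i$ and in $\overline R$ for even $i$, and $\beta_i$ is a path in $\partial R$ of some signed length $s_i$. For a suitable direction of twisting, $f_N(u)$ is represented by
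\begin{equation}\label{eq:path}
\pi(\alpha_1)\,\beta_1'\cdots\pi(\alpha_{2k})\,\beta'_{2k},\qquad\text{where $\beta_i'$ has signed length } s_i+(-1)^iN .
\end{equation}
For large $N$, the sign of this length gives the parity of $i$. Hence the cyclic sequence of arcs and signed lengths in \eqref{eq:path} determines the original closed path. The same is true for its $p$-th power. It remains to recover this cyclic sequence from the conjugacy class of $f_N(u^p)$.

Lift \eqref{eq:path} to a bi-infinite path in the universal cover $\widetilde R\subset\mathbb H^2$. It consists of segments of length $N+O(1)$ in boundary lines $B_i$ of $\widetilde R$, joined by the common perpendiculars of consecutive lines. The lengths of these perpendiculars are bounded above and are bounded away from zero. So two consecutive long segments, together with the perpendicular between them, form a quasi-geodesic with uniform constants. By the local-to-global principle, the whole path is a uniform quasi-geodesic when $N$ is large. Thus $f_N(u)\ne1$, and the path lies within a uniform Hausdorff distance $D$ of the axis of $f_N(u)$.

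Call a boundary line of $\widetilde R$ \emph{marked} if its $D$-neighborhood contains a segment of the axis of length $N/2$. For each fixed $D'$, two distinct boundary lines stay within distance $D'$ of each other only along segments of bounded length. It follows that, for large $N$, the marked lines are exactly the lines $B_i$. It also follows that they are pairwise distinct, and that they occur along the axis in the order of their indices.

Therefore the oriented axis determines the sequence $(B_i)$, up to a shift of the index. So it also determines the common perpendiculars of consecutive lines, and the signed distances between their feet. The deck transformation $f_N(u^p)$ shifts this sequence by $2kp$ steps. The quotient by this shift is the required cyclic sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
Conjugate elements are clearly $\SL_n$-equivalent. For free groups, the converse is Theorem~\ref{thm:free}. Let $u,v\in\pi_1(S)$ be non-conjugate. By Lemma~\ref{lem:fold}, there is $f:\pi_1(S)\to F$ such that $f(u)$ and $f(v)$ are non-conjugate. By Theorem~\ref{thm:free}, some $\sigma:F\to\SL_n(\bC)$ gives them different traces. Then $\sigma\circ f$ separates $u$ from $v$.
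\end{proof}

The representations $\sigma\circ f_N$ are far from being Hitchin. They are, however, joined to Hitchin representations by complex cataclysms along $\partial R$, as we now explain. Let $\sigma$ be a representation of $F$ into any group, and let $z=(z_0,\dots,z_g)$, where $z_i$ commutes with $\sigma(c_i)$. Take the flat bundles on $R$ and $\overline R$ defined by $\sigma$, and glue them along the $i$-th boundary component by $z_i$. We denote the resulting representation of $\pi_1(S)$ by $\rho_{\sigma,z}$. Its values on generators are fixed words in the $z_i^{\pm1}$ and in values of $\sigma$. With the appropriate direction of gluing,
\begin{equation}\label{eq:glue}
\rho_{\sigma,z}\text{ is conjugate to }\sigma\circ f_N\qquad\text{when }z_i=\sigma(c_i)^N\text{ for all }i .
\end{equation}

\begin{lemma}\label{lem:closure}
Let $\G$ and $\mathcal X$ be as in Section~\ref{sec:hitchin}. Then $\sigma\circ f_N\circ\phi_j\in\mathcal X$ for all $\sigma:F\to\G$ and all $N$ and $j$.
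\end{lemma}

\begin{proof}
Since $\mathcal X$ is invariant under $\phi_j$, it suffices to treat $\sigma\circ f_N$. Let $\mathcal Y$ be the variety of pairs $(\sigma,z)$ such that the centralizer of each $\sigma(c_i)$ is a maximal torus and contains $z_i$. It is a bundle of tori over a dense open subset of $\G^g$, so it is irreducible.

The hyperbolic structure of $S$ is obtained by gluing two copies of $R$ by the reflections in the boundary lines. These reflections are elements of $\PGL_2(\bR)\subset\PGL_2(\bC)$ that commute with the boundary holonomies. Applying $\tau$, we obtain a point of $\mathcal Y$ at which $\rho_{\sigma,z}$ is Fuchsian. Since $\mathcal X$ contains a neighborhood of this representation and $\mathcal Y$ is irreducible, $\rho_{\sigma,z}\in\mathcal X$ for all $(\sigma,z)\in\mathcal Y$. By \eqref{eq:glue}, we have $\sigma\circ f_N\in\mathcal X$ for a dense set of $\sigma$, and hence for all $\sigma$.
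\end{proof}

\subsection{Independence of eigenvalues}\label{sec:eigen}
Let $F$ be free of rank $r\ge2$. Let $\mathcal O$ be the coordinate ring of $\SL_n^r$ over $\bQ$, and let $K$ be its fraction field. For $w\in F$, let $\chi_w=\chi_w^{(n)}\in\mathcal O[T]$ be the characteristic polynomial of $w(x_1,\dots,x_r)$, where $(x_1,\dots,x_r)$ is the generic point. If $w\ne1$, Theorem~\ref{thm:borel} shows that the roots of $\chi_w$ are distinct, and that any $n-1$ of them are algebraically independent.

\begin{lemma}\label{lem:galois}
Let $n\ge2$ and $w\ne1$. Then the Galois group of $\chi_w$ over $K$ is the symmetric group $S_n$.
\end{lemma}

\begin{proof}
We first show that $\chi_w$ is irreducible. Suppose that $\chi_w=P_1P_2$, with $P_1$ and $P_2$ monic and non-constant. By Lemma~\ref{lem:special}, their coefficients lie in $\mathcal O$. These coefficients are invariant under simultaneous conjugation, because $\SL_n$ is connected and a polynomial has only finitely many monic divisors.

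Let $D$ be a central division algebra of degree $n$ over $\bQ$, embedded in $M_n(\overline\bQ)$. Its group $D^1$ of elements of reduced norm one is Zariski dense in $\SL_n$. So there is $x\in(D^1)^r$ such that $w(x)$ has $n$ distinct eigenvalues. By the Skolem--Noether theorem, every Galois conjugate of $x$ is simultaneously conjugate to $x$. Hence the specializations of $P_1$ and $P_2$ at $x$ have rational coefficients. Their values at $w(x)$ are elements of $D$ with product zero, so one of them vanishes. This is impossible, because the minimal polynomial of $w(x)$ has degree $n$.

This proves the lemma for $n=2$. For $n\ge3$, the restriction of $\chi_w$ to $\SL_{n-1}^r$ is the separable polynomial $(T-1)\chi_w^{(n-1)}$. By induction and Lemma~\ref{lem:special}, the Galois group contains the full stabilizer of a root. Being transitive, it equals $S_n$.
\end{proof}

Next we show that the field generated by an eigenvalue determines that eigenvalue, up to powers.

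\begin{lemma}\label{lem:units}
Let $n\ge4$, and let $u,v\in F$ be cyclically reduced words of lengths $L,M\ge1$. Suppose that the fields $K[T]/(\chi_u)$ and $K[T]/(\chi_v)$ are isomorphic over $K$. Then $u^M$ is $\SL_n$-equivalent to $v^{L}$ or to $v^{-L}$.
\end{lemma}

\begin{proof}
Let $E$ be the common field, and let $\xi,\eta\in E$ be roots of $\chi_u$ and $\chi_v$. The elements $\xi^{\pm1}$ and $\eta^{\pm1}$ are integral over $\mathcal O$.

Let $\mathcal N$ be the variety of nilpotent $n\times n$ matrices of rank one. It is smooth and irreducible. Let $\kappa$ be the function field of $\SL_n^r\times\mathcal N^r$ over $\bQ$. The substitution
\begin{equation}\label{eq:subst}
x_i\longmapsto x_i(1+t\nu_i),\qquad(\nu_1,\dots,\nu_r)\in\mathcal N^r,
\end{equation}
embeds $\mathcal O$ into $\kappa[t]$, and $K$ into $\widehat\kappa=\kappa((1/t))$. The degree in $t$ extends uniquely to every finite extension of $\widehat\kappa$. We will factor $\chi_u$ over $\widehat\kappa$.

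Since $\nu_i$ has rank one, all exterior powers of $(1+t\nu_i)^{\pm1}$ have degree at most one in $t$. So every coefficient of $\chi_u$ has degree at most $L$ in $t$. The first and last coefficients are $\pm1$. Hence the coefficient of $t^L$ in $\chi_u$ has the form $T\,Q(T)$, with $\deg Q\le n-2$.

To study $Q$, we restrict to block diagonal matrices $x_i=(x_i',x_i'')\in\SL_2\times\SL_{n-2}$ and $\nu_i=(\nu_i',0)$. Let $\ell_i$ be the kernel of $\nu_i'$, which is also its image. We fix rational matrices $x_i'$ and $\nu_i'$ such that the $2r$ lines $\ell_i$ and $x_i'\ell_i$ are pairwise distinct. In the first block, the coefficients of $t$ in the images of $a_i$ and $a_i^{-1}$ are $x_i'\nu_i'$ and $-\nu_i'x_i'^{-1}$. These matrices satisfy the hypothesis of Lemma~\ref{lem:rankone}. So the trace of $u$ in the first block has a non-zero coefficient $b\in\bQ$ in degree $L$, and $Q$ restricts to
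\[
-b\,\chi_u^{(n-2)}(x_1'',\dots,x_r'').
\]
By Lemma~\ref{lem:galois}, this polynomial is irreducible over the function field of $\SL_{n-2}^r$. We apply Lemma~\ref{lem:special} to the local ring of this subvariety, in which the leading coefficient of $Q$ is invertible. It follows that $Q$ is irreducible over $\kappa$, has degree $n-2$, and has non-zero constant term.

The Newton polygon now shows that $\chi_u$ has one root of degree $L$, one root of degree $-L$, and $n-2$ roots of degree $0$. The factor that corresponds to the last $n-2$ roots reduces to a multiple of $Q$, so it is irreducible. Therefore
\[
E\otimes_K\widehat\kappa=\widehat\kappa\times\widehat\kappa\times E',
\]
where $E'$ is a field of degree $n-2\ge2$ over $\widehat\kappa$, and $\xi$ has degrees $(L,-L,0)$ in the three factors. The same argument applies to $v$, and the decomposition into fields is unique. So $\eta$ has degrees $(\epsilon M,-\epsilon M,0)$ for some sign $\epsilon$. Thus
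\[
\vartheta=\xi^M\eta^{-\epsilon L}
\]
has degree $0$ in every factor.

Let $h$ be a coefficient of the characteristic polynomial of $\vartheta$ for the extension $E/K$. Since $\vartheta$ is integral over $\mathcal O$, we have $h\in\mathcal O$. The substitution \eqref{eq:subst} turns $h$ into a polynomial in $t$ of degree at most $0$. So $h$ is invariant under \eqref{eq:subst}. By continuity, this remains true when some of the $\nu_i$ are zero. Transvections generate $\SL_n$, so $h$ is constant. Hence $\vartheta$ is algebraic over $\bQ$.

Evaluation at the trivial representation extends to a ring homomorphism $\mathcal O[\xi^{\pm1},\eta^{\pm1}]\to\bC$. This homomorphism sends $\xi$ and $\eta$ to $1$, and it is injective on the field $\bQ[\vartheta]$. Therefore $\vartheta=1$, that is, $\xi^M=\eta^{\epsilon L}$. Taking traces from $E$ to $K$ completes the proof.
\end{proof}

For $w\ne1$, let $V_w$ be the subspace of the $\bQ$-vector space $\overline K^\times\otimes_\bZ\bQ$ spanned by the roots of $\chi_w$. The only linear relation among these roots comes from the determinant, so $\dim V_w=n-1$.

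\begin{theorem}\label{thm:eigen}
Let $n\ge8$. Let $w_1,\dots,w_m$ be non-trivial elements of $F$ such that, for $i\ne j$, no non-trivial power of $w_i$ is conjugate to a power of $w_j$. Then the sum $V_{w_1}+\dots+V_{w_m}$ is direct.
\end{theorem}

\begin{proof}
We may assume that the $w_i$ are cyclically reduced. By Lemma~\ref{lem:galois}, the absolute Galois group of $K$ acts on $V_{w_i}$ through the standard representation of $S_n$. This representation is irreducible and faithful.

If the sum is not direct, then some $V_{w_i}$ is contained in the sum of the others. So it is isomorphic, as a Galois module, to some $V_{w_j}$ with $j\ne i$. Comparing the kernels of the two actions, we see that $\chi_{w_i}$ and $\chi_{w_j}$ have the same splitting field. Since $n\ne6$, all subgroups of index $n$ in $S_n$ are conjugate. Hence $K[T]/(\chi_{w_i})$ and $K[T]/(\chi_{w_j})$ are isomorphic over $K$. By Lemma~\ref{lem:units}, a non-trivial power of $w_i$ is $\SL_n$-equivalent to a power of $w_j$. By Theorem~\ref{thm:free}, these powers are conjugate, which is a contradiction.
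\end{proof}

\section{Applications}\label{sec:app}

\subsection{Length functions on Hitchin components}
Recall that centralizers of non-trivial elements of $\pi_1(S)$ are cyclic. So if two non-trivial elements have conjugate non-trivial powers, then they are conjugate to powers of a single primitive element.

\begin{proof}[Proof of Theorem~\ref{thm:independence}]
Let $\G=\PGL_n(\bC)$, and fix $\rho_0\in\mathcal H$. For $\rho\in\mathcal X$ near $\rho_0$, let $\mu_{i1},\dots,\mu_{in}$ be the eigenvalues of $\rho(\gamma_i)$, in order of decreasing modulus. They are defined up to a common scalar. The ratios
\[
y_{ik}=\mu_{ik}/\mu_{i,k+1}
\]
are holomorphic germs at $\rho_0$, and they are algebraic over $\bC(\mathcal X)$. The function $\ell^{\alpha_k}_{\gamma_i}$ extends to the holomorphic germ $z_{ik}=\log y_{ik}$.

We claim that no non-trivial monomial in the $y_{ik}$ is constant. Suppose otherwise. Then $\prod_{i,k}\mu_{ik}^{e_{ik}}$ equals a constant $b$, where the integers $e_{ik}$ are not all zero and $\sum_ke_{ik}=0$ for each $i$. The function
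\[
\Phi=\prod_{(\varpi_1,\dots,\varpi_m)\in (S_n)^m}\Big(\prod_{i,k}\mu_{i,\varpi_i(k)}^{e_{ik}}-b\Big)
\]
is symmetric in the eigenvalues of each $\rho(\gamma_i)$, and it is unchanged when they are rescaled. So it is a regular function on $\mathcal X$. It vanishes near $\rho_0$, and hence on all of $\mathcal X$.

Apply Lemma~\ref{lem:fold} to $\{\gamma_1,\dots,\gamma_m\}$ to obtain $f:\pi_1(S)\to F$. The elements $w_i=f(\gamma_i)$ satisfy the hypothesis of Theorem~\ref{thm:eigen}. By Lemma~\ref{lem:closure}, $\Phi$ vanishes at the image of $\sigma\circ f$ for every $\sigma:F\to\SL_n(\bC)$. Taking $\sigma$ trivial gives $b=1$. Taking $\sigma$ to be the generic point, we find that one factor of $\Phi$ vanishes in $\overline K$. In other words, a sum of vectors, one from each $V_{w_i}$, is zero. The vector in $V_{w_i}$ is non-zero whenever $(e_{ik})_k\ne0$, because these exponents sum to zero. This contradicts Theorem~\ref{thm:eigen} and proves the claim.

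Let $d$ be the generic rank of the Jacobian matrix of the $z_{ik}$. This is also the rank for the $y_{ik}$. The $y_{ik}$ are algebraic functions on $\mathcal X$, so the field $\bC(y_{ik})$ has transcendence degree exactly $d$. By Theorem~\ref{thm:ax}, the field $\bC(y_{ik},z_{ik})$ has transcendence degree at least $m(n-1)+d$. Hence the $m(n-1)$ germs $z_{ik}$ are algebraically independent. A polynomial relation among the functions $\ell^{\alpha_k}_{\gamma_i}$ on $\mathcal H$ would also hold for these germs, so there is none.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
Choose one element $\gamma$ for each primitive unoriented closed geodesic. There are countably many non-zero rational polynomials in the functions $\ell_\gamma^{\alpha_k}$. By Theorem~\ref{thm:independence}, each of them vanishes on a proper analytic subset. So, for generic $\rho$, the numbers $\ell_\gamma^{\alpha_k}(\rho)$ are algebraically independent over $\bQ$.

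The Hilbert length of $\gamma$ is $\sum_k\ell_\gamma^{\alpha_k}$. With the metric given by the Killing form, the square of the translation length of $\gamma$ is a non-zero rational quadratic form in the $\ell_\gamma^{\alpha_k}$. The corollary follows, since non-constant polynomials in disjoint sets of variables are algebraically independent.
\end{proof}

\subsection{Other split groups}

\begin{proof}[Proof of Theorem~\ref{thm:other}]
The root system of $\G$ contains a subsystem of type $A_7$. So there is a non-trivial homomorphism $\iota:\SL_8(\bC)\to\G$. There are countably many pairs $(u,v)$, and the Jordan projections are analytic. It therefore suffices to show that $v$ is conjugate to $u^{\pm1}$ whenever $\lambda(\rho(u))=\lambda(\rho(v))$ holds for all $\rho\in\mathcal H$. We may assume that $u$ and $v$ are non-trivial.

Under this assumption, $\Ad\rho(u)$ and $\Ad\rho(v)$ have the same characteristic polynomial for all $\rho\in\mathcal H$, and hence for all $\rho\in\mathcal X$. Let $f$ be given by Lemma~\ref{lem:fold} for $\{u,v\}$. By Lemma~\ref{lem:closure}, we may take $\rho=\iota\circ\sigma\circ f$, where $\sigma$ is the generic representation of $F$ into $\SL_8$. The representation $\Ad\circ\,\iota$ has a non-zero weight. The corresponding eigenvalue of $\Ad\rho(u)$ defines a non-zero vector in $V_{f(u)}$. It is also an eigenvalue of $\Ad\rho(v)$, so this vector lies in $V_{f(v)}$.

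By Theorem~\ref{thm:eigen}, the elements $f(u)$ and $f(v)$ have conjugate non-trivial powers. By Lemma~\ref{lem:fold}, so do $u$ and $v$. Hence they are conjugate to $\gamma^a$ and $\gamma^b$ for some primitive $\gamma$. Comparing their Jordan projections at a Fuchsian representation gives $|a|=|b|$.
\end{proof}

\subsection{Conjugacy separability}
The following reduction modulo a small prime is the standard one; compare \cite{bourabee,llm}.

\begin{proof}[Proof of Theorem~\ref{thm:conj}]
We first construct finitely many representations
\[
\rho:\Gamma\to\GL_8\big(\bZ[x_1,\dots,x_m,\Delta^{-1}]\big),\qquad 0\ne \Delta\in\bZ[x_1,\dots,x_m],
\]
such that any two non-conjugate elements have different traces in one of them. If $\Gamma$ is free, we send the generators to matrices of indeterminates and invert their determinants. This works by Theorem~\ref{thm:free}.

Now let $\Gamma=\pi_1(S)$. Let $\sigma$ be the representation of $F=\pi_1(R)$ just described, and put $z_i=\sum_{k=0}^7y_{ik}\,\sigma(c_i)^k$, with new indeterminates $y_{ik}$. We also invert the determinants of the $z_i$, and take the three representations $\rho_{\sigma,z}\circ\phi_j$ for $j=1,2,3$. By the Cayley--Hamilton theorem and \eqref{eq:glue}, they specialize to conjugates of $\sigma'\circ f_N\circ\phi_j$ for every $N$ and every $\sigma':F\to\GL_8(\bC)$. So they have the required property by Lemma~\ref{lem:fold} and Theorem~\ref{thm:free}.

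Let $u$ and $v$ be non-conjugate and of length at most $L$, and let $\rho$ be one of these representations that separates them. Fix $e$ such that $\Delta^e\rho(s)$ has polynomial entries for every generator $s$ and its inverse. Then
\[
Q=\Delta^{eL+1}\big(\tr\rho(u)-\tr\rho(v)\big)
\]
is a non-zero integer polynomial divisible by $\Delta$. Its degree is at most $C_1L$, and its coefficients have absolute value at most $\exp(C_1L)$, for a constant $C_1$ that does not depend on $u$ and $v$.

By Chebyshev's estimates, there is a constant $C$ such that the product of the primes in $(C_1L,CL]$ exceeds $\exp(C_1L)$ for all $L\ge1$. So $Q$ is non-zero modulo one of these primes $p$. Since $\deg Q<p$, there is a point of $\bF_p^m$ at which $Q$ does not vanish. At this point $\Delta\ne0$, and $\rho$ specializes to the required representation into $\GL_8(\bF_p)$. Finally, this group has order less than $p^{64}$.
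\end{proof}

The number $8$ arises as $2\cdot4$. The factor $2$ separates a generator from its inverse, and the factor $4$ is the number of points in Theorem~\ref{thm:necklace}. The rest of the argument is less demanding: for $n\ge4$ with $n\ne6$, our proof gives Theorem~\ref{thm:independence} as soon as Theorem~\ref{thm:free} is known for that $n$. We end with the remaining cases.

\begin{question}
Do Theorems~\ref{thm:trace} and~\ref{thm:independence} hold for $3\le n\le7$? In particular, does a generic convex real projective structure on $S$ have simple Hilbert length spectrum?
\end{question}

\end{document}
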